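\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\I}{\mathbb I}
\newcommand{\Ib}{\mathbb I_\bullet}
\newcommand{\Iw}{\mathbb I_\circ}
\newcommand{\wb}{w_\bullet}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\HH}{\mathbf H}
\newcommand{\A}{\mathsf A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
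\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hr}{\widehat\rho}
\newcommand{\ent}[3]{\langle #1\,|\,#2\,|\,#3\rangle}

\begin{document}

\title[$\imath$Quantum groups and universal $K$-matrices]{$\imath$Quantum groups and the classification of universal $K$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the universal $K$-matrices of the quantum group of an arbitrary symmetrizable Kac--Moody algebra, allowing their entries to be operators on a finite-dimensional space. Up to a central character, every irreducible one comes from a simple module over an $\imath$quantum group, attached to a unique generalized Satake diagram. The scalar case proves a conjecture of Regelskis and Vlaar on quasitriangular coideal subalgebras and extends it to Kac--Moody type. In finite type, we obtain the characters and the finite-dimensional simple modules of reflection equation algebras in terms of $\imath$quantum groups.
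\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The $\imath$quantum groups of Letzter \cite{Le02} and Kolb \cite{Ko14} are coideal subalgebras $\Ui$ of a quantum group $\U$, defined by explicit generators that are read off from a Satake diagram $(\I=\Ib\cup\Iw,\tau)$. Their structure theory is now well developed. For instance, Lu, Wang and Zhang \cite{LWZ24} gave Drinfeld type presentations for several families of quasi-split affine type, with a view to finite-dimensional representations and to integrable models with boundary.

The connection with such models is the reflection equation of Cherednik and Sklyanin \cite{Ch84,Sk88}. Every $\imath$quantum group provides a universal solution, called a universal $K$-matrix. This is due to Bao and Wang \cite{BW18}, Balagovi\'c and Kolb \cite{BK19}, and Appel and Vlaar \cite{AV22}. More generally, every $\Ui$-module provides a solution with operator entries \cite{Ko20,AV25b}. In affine type these universal solutions give rise to trigonometric $K$-matrices \cite{AV25a}.

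It is natural to ask whether there are any other universal solutions. Regelskis and Vlaar \cite{RV20} extended the construction to the larger class of \emph{generalized} Satake diagrams. They conjectured that in finite type this accounts for every coideal subalgebra with a universal $K$-matrix.

\subsection{}
The goal of this paper is to answer this question for all symmetrizable Kac--Moody algebras, and for solutions with operator entries. Fix a diagram involution $\tau$ and a finite-dimensional space $M$. A $K$-matrix with values in $M$ is a natural family of invertible operators $\cK_V$ on $V\otimes M$, for $V$ an integrable highest weight module, which satisfies the usual coproduct identity (Definition~\ref{def:K}). No coideal subalgebra is assumed to be given.

Our main result, Theorem~\ref{thm:main}, states that \emph{every irreducible $K$-matrix is obtained, up to a central character, from a finite-dimensional simple module over the $\imath$quantum group of a unique generalized Satake diagram $(\Ib,\tau)$}. Conversely, each such module gives an irreducible $K$-matrix. The quasi-split $\imath$quantum groups, such as those in \cite{LWZ24}, correspond to the $K$-matrices whose entries between highest weight vectors are nonzero.

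For $\dim M=1$ we obtain a parametrization of all universal $K$-matrices (Corollary~\ref{cor:scalar}) and the conjecture of Regelskis and Vlaar in Kac--Moody generality (Corollary~\ref{cor:RV}). In finite type, the theorem describes the finite-dimensional simple modules over reflection equation algebras, and in particular over the Joseph--Letzter locally finite part of $\U$ (Corollary~\ref{cor:REA}). It also gives all irreducible invertible solutions of the matrix reflection equation for the vector representations of types $A$, $B$, $C$ and $G_2$ (Corollary~\ref{cor:matrix}).

\subsection{}
Several special cases were known. Mudrov \cite{Mu02} found the characters of the reflection equation algebra of $\mathfrak{gl}_n$. Kolb and Stokman \cite{KS09} attached a coideal subalgebra to a character. De Commer and Matassa \cite{DM20} related $*$-characters to quantum flag manifolds and symmetric spaces, and De Commer and Moore \cite{DM24} studied $*$-representations in type $A$. The semiclassical counterpart of the scalar problem is the zero locus of a Poisson structure on twisted conjugacy classes, studied by J.-H.~Lu \cite{Lu14}. To our knowledge, the general classification is new already for scalar $K$-matrices in finite type.

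Our proof recovers the Satake diagram from the action of $\cK$ on highest weight vectors. The lowest component of $\cK v_\lambda$ is a normal element, as in Joseph's study of quantum function algebras \cite{Jo95}. It has weight $w\lambda$ for a Weyl group element $w$. The key step shows that, unless $w$ is the longest element of a parabolic subgroup, a $q$-Weyl algebra acts on $M$ with a nilpotent generator, which is impossible. We then locate the generators of an $\imath$quantum group among the entries of a dressed form of $\cK$. Their relations follow from a variant of Letzter's coideal argument \cite{Le02,Ko14}, without any use of $\imath$Serre relations. A trace computation excludes the diagrams that are not generalized Satake diagrams.

\subsection{}
Two problems are left open. First, we do not classify the finite-dimensional simple $\Ui$-modules themselves. See \cite{Sch26} for the one-dimensional ones in finite and affine type, and \cite{SW26,Wa26} for recent results in type AIII. Second, in affine type we treat $K$-matrices that act on integrable highest weight modules. Solutions with spectral parameter that are defined only on finite-dimensional modules are not covered.

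\subsection{}
The paper is organized as follows. Section~\ref{sec:prelim} introduces $K$-matrices and $\imath$quantum groups. Section~\ref{sec:diagram} attaches a diagram to an irreducible $K$-matrix, and Section~\ref{sec:algebra} constructs an action of an $\imath$quantum group on $M$. The classification and its consequences are given in Section~\ref{sec:class}. A rank two identity is verified in Appendix~\ref{app}.

\section{$K$-matrices and $\imath$quantum groups}\label{sec:prelim}

In this section we fix conventions, define $K$-matrices and their coideal algebras, and recall the $K$-matrices of $\imath$quantum groups.

\subsection{Quantum groups and $R$-matrices}

Let $(c_{ij})_{i,j\in\I}$ be a symmetrizable generalized Cartan matrix, with root lattice $Q$ and Weyl group $W$. Let $\tau$ be a diagram automorphism with $\tau^2=\id$. Let $P$ be the weight lattice of a realization. As in \cite{Ko14,AV22}, we choose it so that the invariant form is nondegenerate and rational on $P$, and $\tau$ extends to an isometric involution of $P$. In finite type, $P$ may be any $\tau$-stable lattice between $Q$ and the weight lattice. We write $P_{\mathbb Q}=P\otimes\mathbb Q$, denote the dominant weights by $P^+$, and write $\mu\le\nu$ if $\nu-\mu\in Q^+$.

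Let $\F$ be the algebraic closure of $\mathbb C(q)$, with a compatible choice of rational powers of $q$. The quantum group $\U$ is generated by $E_i,F_i$ ($i\in\I$) and $K_\mu$ ($\mu\in P_{\mathbb Q}$), with the usual relations \cite{Lus93}. Here $K_\mu E_i=q^{(\mu,\alpha_i)}E_iK_\mu$, $K_i=K_{\alpha_i}$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. The coproduct is
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad \Delta K_\mu=K_\mu\otimes K_\mu .
\]
We use the subalgebras $\U^\pm$, $\U^0$, $\U^{\ge0}$, $\U^{\le0}$, the counit $\varepsilon$ and the left adjoint action $\ad$. The formulas
\[
\psi(E_i)=-F_{\tau i},\qquad \psi(F_i)=-E_{\tau i},\qquad \psi(K_\mu)=K_{-\tau\mu}
\]
define an algebra involution that reverses the coproduct.

Let $V(\lambda)$ be the simple module with highest weight $\lambda\in P^+$ and highest weight vector $v_\lambda$. Let $\cO$ be the category of direct sums of such modules. By \cite[Proposition 11.4]{Ka90}, for any weights $\mu,\mu'$ of $V(\lambda)$,
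\begin{equation}\label{eq:kac}
(\mu,\mu')=(\lambda,\lambda)\quad\Longleftrightarrow\quad \mu=\mu'\in W\lambda .
\end{equation}
For $w\in W$ we fix an extremal vector $v_{w\lambda}\in V(\lambda)$ and its dual covector $v_{w\lambda}^*$.

Let $\Theta=\sum_{\beta\in Q^+}\Theta_\beta$ be the quasi $R$-matrix. Here $\Theta_\beta\in\U^+_\beta\otimes\U^-_{-\beta}$, $\Theta_0=1$ and $\Theta_{\alpha_i}=(q_i^{-1}-q_i)E_i\otimes F_i$. The $R$-matrix acts on a tensor product of vectors of weights $\nu,\nu'$ as $q^{-(\nu,\nu')}\Theta$. It satisfies
\[
R\Delta=\Delta^{\mathrm{op}}R,\quad (\Delta\otimes\id)R=R_{13}R_{23},\quad (\id\otimes\Delta)R=R_{13}R_{12},\quad (\psi\otimes\psi)R=R_{21}.
\]
Put $S=(\id\otimes\psi)R$, so that $S_{21}=S$. For $V\in\cO$ and $v\in V$ of weight $\nu$ we have finite sums in $V\otimes\U$:
\begin{equation}\label{eq:RS}
R(v\otimes1)=\sum_\beta\Theta_\beta(v\otimes K_{-\nu}),\qquad
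S(v\otimes1)=\sum_\beta(\id\otimes\psi)(\Theta_\beta)(v\otimes K_{\tau\nu}).
\end{equation}

\subsection{$K$-matrices}

Let $M\ne0$ be a finite-dimensional vector space and $\A=\End(M)$.

\begin{definition}\label{def:K}
A \emph{$K$-matrix with values in $M$} is a family of invertible operators $\cK_V$ on $V\otimes M$, natural in $V\in\cO$, such that
\begin{equation}\label{eq:fusion}
\cK_{V\otimes V'}=\cK_V\,S_{V,V'}\,\cK_{V'}\qquad\text{on }V\otimes V'\otimes M .
\end{equation}
\end{definition}

For $v\in V$ we regard $\cK v$ as an element of $V\otimes\A$. Its contraction with a covector $\xi$ is the \emph{entry} $\ent\xi\cK v\in\A$. If $v$ and $\xi$ have weights $\nu$ and $\nu'$, we speak of an entry \emph{from $\nu$ to $\nu'$}.

We call $\cK$ \emph{irreducible} if no proper nonzero subspace of $M$ is stable under all entries. In that case, an operator that commutes with all entries is a scalar. We call $\cK$ \emph{scalar} if $\dim M=1$. The group $Z=\Hom(P/Q,\F^\times)$ of central characters acts on $K$-matrices by $(\zeta\cK)_{V(\lambda)}=\zeta(\lambda)\cK_{V(\lambda)}$.

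Naturality with respect to the braiding gives the reflection equation
\begin{equation}\label{eq:RE}
R\,\cK_V\,S\,\cK_{V'}=\cK_{V'}\,S\,\cK_V\,R .
\end{equation}
Define the \emph{dressed matrix} $\cL_V=R\,\cK_V\,S$, where the second legs of $R$ and $S$ are kept in $\U$. The entries of $\cL^{\pm1}$ lie in $\A\otimes\U$. This algebra acts on $N\otimes M$ for $N\in\cO$, and it is a right $\U$-comodule algebra via $\id\otimes\Delta$. We write $\psi$ also for $\id\otimes\psi$, and set
\begin{align*}
\cZ&=\{b\in\A\otimes\U\mid b\,\cK_N=\cK_N\,\psi(b)\text{ for all }N\in\cO\},\\
\cB&=\{b\in\A\otimes\U\mid(\id\otimes\Delta)b\in\cZ\otimes\U\}.
\end{align*}
Then $\cB=\cB(\cK)$ is the largest subcomodule of $\A\otimes\U$ contained in $\cZ$, and it is a subalgebra.

\begin{lemma}\label{lem:L}
The dressed matrix satisfies \eqref{eq:fusion}, and the entries of $\cL^{\pm1}$ lie in $\cB$.
\end{lemma}

\begin{proof}
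Label the leg in $\U$ by $0$. We have $\cL_{V\otimes V'}=R_{10}\cK_1(R_{20}S_{12}S_{10})\cK_2S_{20}$. Applying $\psi$ to the legs $0$ and $2$ of $R_{10}R_{12}R_{02}=R_{02}R_{12}R_{10}$ gives $S_{10}S_{12}R_{20}=R_{20}S_{12}S_{10}$. Hence $\cL_{V\otimes V'}=\cL_1S_{12}\cL_2$.

Since $\psi(\cL)=S\cK R$, equation \eqref{eq:RE} says that the entries of $\cL^{\pm1}$ lie in $\cZ$. Label the two legs of the coproduct by $0$ and $0'$. Then
\begin{equation}\label{eq:coL}
(\id\otimes\Delta)\cL=R_{10'}\,\cL_{10}\,S_{10'} .
\end{equation}
So these entries span a subcomodule.
\end{proof}

The coalgebra $\U$ is pointed, with grouplike elements $K_\mu$. We shall use the following consequence several times.
\begin{equation}\label{eq:pointed}
\parbox{0.85\textwidth}{If $\U'\subset\U$ is a subcoalgebra and $\cB\cap(\A\otimes\U')\neq0$, then $\cB$ contains a nonzero element $m\otimes K_\mu$ with $K_\mu\in\U'$.}
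\end{equation}

\subsection{$\imath$Quantum groups}\label{ss:iQG}

Let $\Ib\subset\I$ be of finite type, with root lattice $Q_\bullet$ and longest Weyl group element $\wb$. Put $\Iw=\I\setminus\Ib$. We call $\Ib$ \emph{compatible} if $\wb\alpha_i=-\alpha_{\tau i}$ for all $i\in\Ib$. Then $\theta=-\wb\tau$ is an involution of $P_{\mathbb Q}$. Let $P^\theta\subset P_{\mathbb Q}$ be its fixed subspace and $\pr=(1+\theta)/2$. The space $P^\theta$ contains $Q_\bullet$ and all $\alpha_j-\alpha_{\tau j}$. It contains no nonempty sum of simple roots $\alpha_j$ with $j\in\Iw$.

Let $\U_\bullet$ be generated by $E_i,F_i,K_i^{\pm1}$ ($i\in\Ib$), and let $\U^0_\theta$ be spanned by $K_\mu$ ($\mu\in P^\theta$). Put $\HH=\U_\bullet\U^0_\theta$. For $j\in\Iw$, the space $N_j=\ad(\U_\bullet)E_{\tau j}\subset\U^+$ is a finite-dimensional simple $\U_\bullet$-module. Its highest weight vector is Lusztig's $E_j^\sharp=T_{\wb}(E_{\tau j})$, of weight $-\theta\alpha_j$; see \cite{Ko14}.

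For $\gamma\in(\F^\times)^{\Iw}$, let $\Ui_\gamma$ be the subalgebra of $\U$ generated by $\HH$ and the elements
\[
B_j=F_j+\gamma_jE_j^\sharp K_j^{-1}\qquad(j\in\Iw).
\]
It is a right coideal subalgebra. More precisely, if $\{E_a\}$ is a weight basis of $N_j$ that contains $E_j^\sharp$, then
\begin{equation}\label{eq:coB}
\Delta B_j=B_j\otimes K_j^{-1}+\delta_j,\qquad \delta_j=1\otimes F_j+\gamma_j\sum_ah_a\otimes E_aK_j^{-1}.
\end{equation}
Here $h_a\in\HH$, and $h_a=K_{-\theta\alpha_j-\alpha_j}$ for $E_a=E_j^\sharp$.

Following \cite{RV20}, a compatible pair $(\Ib,\tau)$ is a \emph{generalized Satake diagram} if there is no $j=\tau j\in\Iw$ whose connected component in $\Ib\cup\{j\}$ is of type $A_2$. Let $\Gamma$ be the set of all $\gamma$ such that $\gamma_j=\gamma_{\tau j}$ whenever $c_{j,\tau j}=0$ and $\alpha_j\perp Q_\bullet$. For a generalized Satake diagram and $\gamma\in\Gamma$, we call $\Ui_\gamma$ an \emph{$\imath$quantum group}.

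\begin{theorem}[\cite{AV22}; see also \cite{BW18,BK19,RV20}]\label{thm:AV}
For every $\imath$quantum group $\Ui_\gamma$ there is a scalar $K$-matrix $\cK^\gamma$ such that $b\,\cK^\gamma=\cK^\gamma\psi(b)$ for all $b\in\Ui_\gamma$, and $\cK^\gamma v_\lambda\in\F v_{\wb\lambda}$ for all $\lambda\in P^+$.
\end{theorem}

Our $\cK^\gamma$ is the inverse of the semistandard universal $K$-matrix of \cite{AV22}, where the $R$-matrix is our $R_{21}^{-1}$. We denote its dressed matrix by $\cL^\gamma$.

\section{The diagram of a $K$-matrix}\label{sec:diagram}

Throughout Sections~\ref{sec:diagram} and \ref{sec:algebra}, $\cK$ is an irreducible $K$-matrix with values in $M$. In this section we attach to $\cK$ an element $w\in W$ and a grading of $M$. We then show that $w=\wb$ for a compatible subset $\Ib$.

\subsection{The highest weight columns}

By definition, $m\otimes K_\mu$ lies in $\cZ$, or equivalently in $\cB$, if and only if
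\begin{equation}\label{eq:normal}
m\,c=q^{-(\mu,\nu'+\tau\nu)}\,c\,m\qquad\text{for every entry $c$ of $\cK$ from $\nu$ to $\nu'$}.
\end{equation}
In this case $\ker m$ is stable under all entries, so $m$ is zero or invertible. Suppose that $m$ and $c$ are both invertible. Taking determinants in \eqref{eq:normal} gives
\begin{equation}\label{eq:det}
(\mu,\nu'+\tau\nu)=0 .
\end{equation}

Put $x_\lambda=\cK v_\lambda\in V(\lambda)\otimes\A$.

\begin{proposition}\label{prop:w}
There is a unique $w\in W$ such that, for all $\lambda\in P^+$,
\[
x_\lambda=v_{w\lambda}\otimes a_\lambda+(\text{terms of weight}>w\lambda)\qquad\text{with } a_\lambda\neq0 .
\]
The operators $a_\lambda$ are invertible and commute with each other, and $a_\lambda\otimes K_{\tau\lambda-w\lambda}\in\cB$. The map $\theta:=-w\tau$ is an involution.
\end{proposition}

\begin{proof}
Choose an injective $\mathbb Q$-linear map $h\colon P_{\mathbb Q}\to\mathbb R$ that is positive on the simple roots. Let $\nu=\nu(\lambda)$ be the weight occurring in $x_\lambda$ with the smallest value of $h$. Let $\xi$ be a covector of weight $\nu$ with $a:=\ent\xi\cK{v_\lambda}\neq0$. By \eqref{eq:RS},
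\[
\ent\xi\cL{v_\lambda}=a\otimes K_{\tau\lambda-\nu}.
\]
This element lies in $\cB$, so $a$ is invertible. Equation \eqref{eq:det} with $m=c=a$ gives $(\nu,\nu)=(\lambda,\lambda)$. Hence $\nu\in W\lambda$ by \eqref{eq:kac}.

By \eqref{eq:fusion}, $\cK(v_\lambda\otimes v_{\lambda'})=(x_\lambda)_1(K_{\tau\lambda}x_{\lambda'})_2$. The lowest coefficients are invertible, so $\nu(\lambda+\lambda')=\nu(\lambda)+\nu(\lambda')$. Fix a regular dominant weight $\lambda_0$, and write $\nu(\lambda_0)=w\lambda_0$. Comparing norms gives $(w^{-1}\nu(\lambda),\lambda_0)=(\lambda,\lambda_0)$. Since $w^{-1}\nu(\lambda)\le\lambda$, it follows that $\nu(\lambda)=w\lambda$.

Suppose that another choice of $h$ leads to $w'$. Then $x_\lambda$ has invertible coefficients in both weights $w\lambda$ and $w'\lambda$. By \eqref{eq:det}, the difference $w'\lambda-w\lambda$ is orthogonal to $\tau\lambda-w\lambda$ and to $\tau\lambda-w'\lambda$. So it is isotropic, and $w'\lambda=w\lambda$ by \eqref{eq:kac}. Thus $w\lambda$ is minimal for every $h$, and all weights of $x_\lambda$ are $\ge w\lambda$.

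Finally, \eqref{eq:det} for $m=a_\lambda$ and $c=a_{\lambda'}$ reads $(\tau\lambda,w\lambda')=(w\lambda,\tau\lambda')$. So the isometry $\tau w$ is symmetric, and therefore an involution. Moreover $a_\lambda$ and $a_{\lambda'}$ commute by \eqref{eq:normal}.
\end{proof}

Define $P^\theta$ and $\pr$ for this $\theta$ as in \S\ref{ss:iQG}. The vectors $\tau\lambda-w\lambda=(1+\theta)\tau\lambda$ span $P^\theta$, and the form is nondegenerate on $P^\theta$.

\subsection{The grading}

\begin{lemma}\label{lem:grading}
There is a grading $M=\bigoplus_{\beta\in P^\theta}M_\beta$ for which every entry of $\cK$ from $\nu$ to $\nu'$ has degree $-\pr(\nu'+\tau\nu)$. For $\mu\in P^\theta$, let $k_\mu$ act on $M_\beta$ by $q^{(\mu,\beta)}$. Then, for $\mu\in P_{\mathbb Q}$ and $m\ne0$,
\[
m\otimes K_\mu\in\cB\quad\Longleftrightarrow\quad\mu\in P^\theta\ \text{ and }\ m\in\F k_\mu .
\]
\end{lemma}

\begin{proof}
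Choose a common eigenvector of the $a_\lambda$, and assign degree $0$ to it. Its images under products of entries span $M$. By \eqref{eq:normal}, such an image is again a common eigenvector. The eigenvalue of $a_\lambda$ is multiplied by $q^{(\tau\lambda-w\lambda,\beta)}$, where $\beta$ is the sum of the proposed degrees. Different $\beta$ give different systems of eigenvalues, so we obtain a grading. By \eqref{eq:normal}, $k_\mu\otimes K_\mu\in\cB$.

Conversely, let $0\neq m\otimes K_\mu\in\cB$. Equation \eqref{eq:det} with $c=a_\lambda$ gives $(\mu,w\lambda+\tau\lambda)=0$ for all $\lambda$. This means that $\theta\mu=\mu$. Then $mk_\mu^{-1}$ commutes with all entries, so it is a scalar.
\end{proof}

In particular, $a_\lambda\in\F^\times k_{\tau\lambda-w\lambda}$. We are free to replace $k_\mu$ by $\kappa(\mu)k_\mu$ for a character $\kappa\colon P^\theta\to\F^\times$, and we call this \emph{rescaling}.

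We grade $\A\otimes\U$ by giving the weight space $\U_\beta$ the degree $\pr\beta$. The entries of $\cL^{\pm1}$ between weight vectors are then homogeneous. An element of $\A$ of nonzero degree is nilpotent, and this will be combined with the following observation.

\begin{lemma}\label{lem:weyl}
Let $f,r\in\A$ and $c\in\F^\times$ satisfy $rf-q_i^2fr=c$. Then $f$ is not nilpotent.
\end{lemma}

\begin{proof}
We have $rf^n-q_i^{2n}f^nr=c(1+q_i^2+\dots+q_i^{2n-2})f^{n-1}$. So $f^n=0$ implies $f^{n-1}=0$.
\end{proof}

\subsection{Descents}

\begin{lemma}\label{lem:y}
Let $\lambda\in P^+$ with $(\lambda,\alpha_j)>0$. Then $\cK F_jv_\lambda=x_\lambda r+y'$, where $r\in\A$ and all weights of $y'$ are $\ge w\lambda-w\alpha_j$.
\end{lemma}

\begin{proof}
Write $v=v_\lambda$, $x=x_\lambda$, $y=\cK F_jv$ and $n=\langle\lambda,\alpha_j^\vee\rangle$. The vector $z=F_jv\otimes v-q_j^{-n}v\otimes F_jv$ is a highest weight vector of weight $2\lambda-\alpha_j$. By Proposition~\ref{prop:w}, all weights of $\cK z$ are $\ge2w\lambda-w\alpha_j$.

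On the other hand, \eqref{eq:fusion} and \eqref{eq:RS} give
\[
\cK z=y_1\,(K_{\tau(\lambda-\alpha_j)}x)_2+x_1\,x'_2
\]
for some $x'\in V(\lambda)\otimes\A$. Contract the second tensor factor with $v_{w\lambda}^*$, and use that $a_\lambda$ is invertible.
\end{proof}

\begin{proposition}\label{prop:Ib}
The set $\Ib=\{i\in\I\mid w^{-1}\alpha_i<0\}$ is compatible, and $w=\wb$. For each $i\in\Ib$ there is an element $f_i\in\A$ of degree $-\alpha_i$ such that
\[
\widehat F_i:=1\otimes F_i+f_i\otimes K_i^{-1}\in\cB .
\]
\end{proposition}

\begin{proof}
Let $i\in\Ib$ and $j=\tau i$. Since $w\tau=\tau w^{-1}$, the root $\beta:=\theta\alpha_i=-w\alpha_j$ is positive. In particular $\pr\alpha_i\ne0$.

Take $\lambda$ regular, and keep the notation of Lemma~\ref{lem:y} and its proof. We have $E_iv_{w\lambda}\ne0$, so there is a covector $\xi$ of weight $w\lambda+\alpha_i$ with $\xi(E_iv_{w\lambda})=1$. By \eqref{eq:RS},
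\[
\ent\xi\cL v=\xi(x)\otimes K_{\tau\lambda-w\lambda-\alpha_i}+(q_i^{-1}-q_i)\,a_\lambda\otimes F_iK_{\tau\lambda-w\lambda}.
\]
Dividing on the right by a multiple of $a_\lambda\otimes K_{\tau\lambda-w\lambda}$ gives $\widehat F_i\in\cB$. Here $f_i$ has degree $-\pr\alpha_i$, so it is nilpotent.

Now apply the identity $\widehat F_i\cK=\cK\psi(\widehat F_i)$ to $v$ and to $F_jv$. With $[n]_i$ the quantum integer in $q_i$, we get
\begin{align}
(F_i+f_iK_i^{-1})\,x&=q_i^n\,x f_i,\label{eq:Fx}\\
(F_i+f_iK_i^{-1})\,y&=-[n]_i\,x+q_i^{n-2}\,y f_i.\label{eq:Fy}
\end{align}
Suppose that $\beta\neq\alpha_i$. In $y=xr+y'$, the weights of $y'$ are $\ge w\lambda+\beta$. So $y'$ has no component of weight $w\lambda$ or $w\lambda+\alpha_i$. Substitute $y=xr+y'$ in \eqref{eq:Fy}, use \eqref{eq:Fx}, and take the component of weight $w\lambda$. After cancelling $a_\lambda$, we find
\[
rf_i-q_i^2f_ir=q_i^{2-n}[n]_i .
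\]
This contradicts Lemma~\ref{lem:weyl}. Hence $\theta\alpha_i=\alpha_i$ for all $i\in\Ib$.

The descent set of an element of $W$ is of finite type, so $\wb$ is defined. Consider $\wb w\tau=-\wb\theta$. For $i\in\Ib$, it sends $\alpha_i$ to $-\wb\alpha_i>0$. For $l\notin\Ib$, the root $-\theta\alpha_l=\tau w^{-1}\alpha_l$ is positive. It does not lie in $Q_\bullet$, because $\theta$ fixes $Q_\bullet$. So $\wb$ keeps it positive. Thus $\wb w$ sends all simple roots to positive roots, and $w=\wb$. Compatibility now follows from $\theta\alpha_i=\alpha_i$ for $i\in\Ib$.
\end{proof}

\section{The $\imath$quantum group of a $K$-matrix}\label{sec:algebra}

In this section we make $M$ into a module over an $\imath$quantum group of type $(\Ib,\tau)$. If $\rho$ is a representation on $M$ of a right coideal subalgebra of $\U$, we write $\hr=(\rho\otimes\id)\Delta$.

\subsection{The black nodes}

\begin{proposition}\label{prop:H}
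After rescaling, there is a homomorphism $\rho\colon\HH\to\A$ such that $\rho(K_\mu)=k_\mu$, $\rho(F_i)=f_i$ and $\hr(\HH)\subset\cB$.
\end{proposition}

\begin{proof}
Let $i\in\Ib$, write $k_i=k_{\alpha_i}$, and take $\lambda$ regular. By Lemma~\ref{lem:y}, all weights of $\cK F_{\tau i}v_\lambda$ are $\ge w\lambda$. Hence \eqref{eq:RS} gives
\[
\ent{v^*_{w\lambda}}\cL{F_{\tau i}v_\lambda}=(m\otimes1+c\,a_\lambda\otimes E_i)\,(1\otimes K_{\tau\lambda-w\lambda-\alpha_i})
\]
with $m\in\A$ and $c\in\F^\times$. By Lemma~\ref{lem:grading}, we obtain an element
\[
\widehat E_i=e_i\otimes1+k_i\otimes E_i\in\cB,\qquad\deg e_i=\alpha_i .
\]
For $i,l\in\Ib$ we compute
\[
[\widehat E_i,\widehat F_l]=\Big([e_i,f_l]-\frac{\delta_{il}\,k_i}{q_i-q_i^{-1}}\Big)\otimes K_l^{-1}+\frac{\delta_{il}\,k_i\otimes K_i}{q_i-q_i^{-1}} .
\]
By Lemma~\ref{lem:grading}, the expression in parentheses lies in $\F k_l^{-1}$. For $i\ne l$ it has nonzero degree, so $[e_i,f_l]=0$. For $i=l$ we get
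\[
[e_i,f_i]=\frac{k_i-c_ik_i^{-1}}{q_i-q_i^{-1}},\qquad c_i\in\F.
\]
If $c_i=0$, then $r=k_i^{-1}e_i$ and $f=f_i$ contradict Lemma~\ref{lem:weyl}. Rescaling replaces $e_i$ by $\kappa(\alpha_i)e_i$ and $c_i$ by $\kappa(\alpha_i)^2c_i$. So we may assume that all $c_i=1$.

The Serre polynomials are skew-primitive. Hence a Serre polynomial in the $\widehat E_i$, or in the $\widehat F_i$, equals $m\otimes K_\mu$, where $m$ is the same polynomial in the $e_i$, or in the $f_i$. Since $m$ has nonzero degree, it vanishes by Lemma~\ref{lem:grading}. So $\rho(E_i)=e_i$ defines the required homomorphism.
\end{proof}

\subsection{The white nodes}

For $V=V(\lambda)$, put $V^0=\U_\bullet v_\lambda$. This finite-dimensional space contains all weight spaces of weight $\ge\wb\lambda$, so $x_\lambda\in V^0\otimes\A$. Under $\psi\hr(\U_\bullet)$, the subspace $v_\lambda\otimes M$ generates $V^0\otimes M$. Hence
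\begin{equation}\label{eq:V0}
\cK(V^0\otimes M)=V^0\otimes M .
\end{equation}

\begin{proposition}\label{prop:B}
For each $j\in\Iw$ there are $\gamma_j\in\F^\times$ and $b_j\in\A$ such that, with $\delta_j$ as in \eqref{eq:coB},
\[
\widehat B_j:=b_j\otimes K_j^{-1}+(\rho\otimes\id)\delta_j\in\cB .
\]
\end{proposition}

\begin{proof}
Choose $\lambda\in P^+$ with $(\lambda,\alpha_j)>0$ and $(\lambda,\alpha_i)=0$ for $i\neq j$. Put $v=v_\lambda$. Then $V^0=\F v$ and $x_\lambda=v\otimes a_\lambda$. The space $V^1=\U_\bullet F_jv$ is a simple $\U_\bullet$-module.

By Lemma~\ref{lem:y}, $\cK F_jv\in(V^0\oplus V^1)\otimes\A$. As in \eqref{eq:V0}, it follows that $\cK$ preserves the finite-dimensional space $(V^0\oplus V^1)\otimes M$. So we can write
\[
\cK^{-1}F_jv=v\otimes m_0+\sum_zz\otimes m_z ,
\]
where $z$ runs over a weight basis of $V^1$ and some $m_z$ is nonzero.

Put $\varphi(z)=\ent{v^*}{S^{-1}}z\in\U$. The covector $v^*$ is $\U_\bullet$-invariant, so $R\Delta=\Delta^{\mathrm{op}}R$ implies
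\[
\varphi(\psi(u)z)=\ad(u)\varphi(z)\qquad(u\in\U_\bullet).
\]
Also $\varphi(F_jv)\in\F^\times E_{\tau j}K_{-\tau\lambda}$, and $K_{\tau\lambda}$ commutes with $\U_\bullet$. So $\varphi$ is a bijection from $V^1$ onto $N_jK_{-\tau\lambda}$.

From $\cL^{-1}=S^{-1}\cK^{-1}R^{-1}$ we obtain, with $c\in\F^\times$,
\begin{equation}\label{eq:Linv}
\ent{v^*}{\cL^{-1}}{F_jv}=c\,a_\lambda^{-1}\otimes K_{\lambda-\tau\lambda}F_j+\Big(m_0\otimes K_{-\tau\lambda}+\sum_zm_z\otimes\varphi(z)\Big)(1\otimes K_{\lambda-\alpha_j}).
\end{equation}
Multiply on the left by $c^{-1}a_\lambda\otimes K_{\tau\lambda-\lambda}$. The result is a homogeneous element
\[
b\in\cB\cap\big(1\otimes F_j+\A\otimes(\F\oplus N_j)K_j^{-1}\big)
\]
whose component along $N_j$ is nonzero.

Let $\mathcal D$ be the space of all $D\in\A\otimes(\F\oplus N_j)K_j^{-1}$ of degree $-\pr\alpha_j$ such that
\[
(\id\otimes\Delta)D\in D\otimes K_j^{-1}+\cB\otimes\U .
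\]
We claim that if $D\in\mathcal D$ has a nonzero component along $N_j$, then the coefficient of $E_j^\sharp K_j^{-1}$ in $D$ is a nonzero multiple of $k_{-\theta\alpha_j-\alpha_j}$.

To see this, let $E_a$ have maximal weight $\beta$ among the basis vectors of $N_j$ that occur in $D$. Let $m$ be its coefficient. Taking the coefficient of $E_aK_j^{-1}$ in the last leg of $(\id\otimes\Delta)D$ shows that $m\otimes K_{\beta-\alpha_j}\in\cB$. So $m\in\F^\times k_{\beta-\alpha_j}$, and $m$ has degree $0$. By homogeneity, its degree is also $-\pr(\alpha_j+\beta)=-\theta\alpha_j-\beta$. Hence $\beta=-\theta\alpha_j$, which proves the claim.

The element $b-1\otimes F_j$ lies in $\mathcal D$. We define $\gamma_j\ne0$ to be the multiple given by the claim. Coassociativity gives
\[
(\id\otimes\Delta)\delta_j=\delta_j\otimes K_j^{-1}+(\Delta\otimes\id)\delta_j .
\]
Together with $\hr(\HH)\subset\cB$, this shows that $b-(\rho\otimes\id)\delta_j\in\mathcal D$. In this element the coefficient of $E_j^\sharp K_j^{-1}$ is zero. By the claim, it has the form $b_j\otimes K_j^{-1}$.
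\end{proof}

\begin{lemma}\label{lem:plus}
We have $\cB\cap(\A\otimes\U^{\ge0})\subset\A\otimes\HH$.
\end{lemma}

\begin{proof}
Let $p$ lie in the intersection. Let $p_+$ be the sum of its components whose weight in $\U$ is not in $Q_\bullet$. Since $p$ preserves $V^0\otimes M$, so does $\psi(p)=\cK^{-1}p\,\cK$, by \eqref{eq:V0}. Therefore $\psi(p_+)$ kills $v_\lambda\otimes M$ for all $\lambda\in P^+$. Taking $\lambda$ sufficiently dominant gives $p_+=0$.

So $p\in\A\otimes\U_\bullet\U^0$. Now $\U_\bullet\U^0$ is the direct sum of the subcoalgebras $\HH K_\mu$, for $\mu\in P_{\mathbb Q}/P^\theta$. The corresponding components of $p$ lie in $\cB$. Those with $\mu\notin P^\theta$ vanish by \eqref{eq:pointed} and Lemma~\ref{lem:grading}.
\end{proof}

\subsection{The relations}

We do not yet know that $(\Ib,\tau)$ is a generalized Satake diagram, or that $\gamma\in\Gamma$. Nevertheless the algebra $\Ui_\gamma$ is defined.

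\begin{proposition}\label{prop:rho}
The homomorphism $\rho$ extends to $\Ui_\gamma$, with $\rho(B_j)=b_j$ and $\hr(\Ui_\gamma)\subset\cB$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the free product of $\HH$ with the free algebra on symbols $\mathsf b_j$ ($j\in\Iw$). Filter it by the degree in these symbols. Define three homomorphisms:
\begin{itemize}
\item $\pi\colon\mathcal F\to\Ui_\gamma$ is the identity on $\HH$ and sends $\mathsf b_j\mapsto B_j$;
\item $\chi\colon\mathcal F\to\A$ equals $\rho$ on $\HH$ and sends $\mathsf b_j\mapsto b_j$;
\item $\delta\colon\mathcal F\to\mathcal F\otimes\U$ equals $\Delta$ on $\HH$ and sends $\mathsf b_j\mapsto\mathsf b_j\otimes K_j^{-1}+\delta_j$.
\end{itemize}
Then $(\pi\otimes\id)\delta=\Delta\pi$. The map $\widehat\chi=(\chi\otimes\id)\delta$ takes values in $\cB$, and $(\id\otimes\varepsilon)\widehat\chi=\chi$.

We show by induction on $n$ that $\chi$ kills $\ker\pi\cap\mathcal F_{\le n}$. The case $n=0$ is clear. For $n>0$, let $\U_{[n]}$ be the sum of the subcoalgebras $\HH K_{-\beta}$, where $\beta$ runs over the sums of $n$ simple roots $\alpha_j$ with $j\in\Iw$. By \eqref{eq:coB},
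\[
\delta(\mathcal F_{\le n})\subset\mathcal F_{\le n}\otimes\U_{[n]}+\mathcal F_{\le n-1}\otimes\U .
\]
Let $u\in\ker\pi\cap\mathcal F_{\le n}$. Then $\delta(u)\in\ker\pi\otimes\U$. Choose a linear complement of $\U_{[n]}$ in $\U$. The component of $\delta(u)$ along this complement has its first leg in $\ker\pi\cap\mathcal F_{\le n-1}$, so it is killed by $\chi$.

Hence $\widehat\chi(u)\in\cB\cap(\A\otimes\U_{[n]})$. The coalgebra $\U_{[n]}$ contains no $K_\mu$ with $\mu\in P^\theta$. So this intersection is zero, by \eqref{eq:pointed} and Lemma~\ref{lem:grading}. Thus $\chi(u)=0$.
\end{proof}

Combining this with Lemma~\ref{lem:grading}, we see that
\begin{equation}\label{eq:kill}
K_\mu\in\Ui_\gamma\ \text{ and }\ \mu\notin P^\theta\quad\Longrightarrow\quad\rho(K_\mu)=0 .
\end{equation}

\begin{proposition}\label{prop:Satake}
The pair $(\Ib,\tau)$ is a generalized Satake diagram. After a further rescaling, $\gamma\in\Gamma$.
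\end{proposition}

\begin{proof}
Suppose that $j=\tau j\in\Iw$ has a component $\{i,j\}$ of type $A_2$ in $\Ib\cup\{j\}$. Put $p=q_i$ and $[2]=p+p^{-1}$. Let
\[
\Omega=F_iE_i+\frac{pK_i+p^{-1}K_i^{-1}}{(p-p^{-1})^2}
\]
be the Casimir element at the node $i$. In Appendix~\ref{app} we verify that
\begin{equation}\label{eq:A2}
B_j^2F_i-[2]B_jF_iB_j+F_iB_j^2=\gamma_j(p-p^{-1})\,\Omega-\frac{\gamma_j[2]}{p-p^{-1}}\,K_i^{-1}K_j^{-2}.
\end{equation}
So $K_i^{-1}K_j^{-2}\in\Ui_\gamma$, and \eqref{eq:kill} gives
\[
b_j^2f_i-[2]b_jf_ib_j+f_ib_j^2=\gamma_j(p-p^{-1})\rho(\Omega).
\]
Multiply by $k_i$ and take the trace on $M$. Since $k_ib_j=p\,b_jk_i$, the left side gives
\[
(p^2-[2]p+1)\Tr(k_if_ib_j^2)=0 .
\]
On a simple $n$-dimensional $U_p(\mathfrak{sl}_2)$-module of either sign type, the trace of $K_i\Omega$ equals $[2n]_i/(p-p^{-1})^2$. A nonempty sum of such terms is nonzero, so we have a contradiction.

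For the second assertion, take one $j$ from each two-element $\tau$-orbit in $\Iw$. The vectors $\alpha_{\tau j}-\alpha_j\in P^\theta$ are linearly independent modulo $Q_\bullet$. Suppose that $\alpha_j\perp Q_\bullet$. Rescaling by a character $\kappa$ that is trivial on $Q_\bullet$ then multiplies $\gamma_j/\gamma_{\tau j}$ by $\kappa(\alpha_j-\alpha_{\tau j})^2$. So we can make all these ratios equal to $1$.
\end{proof}

\subsection{The scalar case}

For $\gamma\in\Gamma$, let $\Sigma_\gamma$ be the set of all $\sigma\in\F^{\Iw}$ such that $B_j\mapsto\sigma_j$ extends the counit of $\HH$ to a character $\rho_\sigma$ of $\Ui_\gamma$. Put $\Ui_{\gamma,\sigma}=\hr_\sigma(\Ui_\gamma)$. This is the right coideal subalgebra of $\U$ generated by $\HH$ and the elements $B_j+\sigma_jK_j^{-1}$.

\begin{proposition}\label{prop:scalar}
If $\cK$ is scalar, then $\cB=\Ui_{\gamma,\sigma}$ for unique $\gamma\in\Gamma$ and $\sigma\in\Sigma_\gamma$. This algebra is generated by $\U^0_\theta$, the entries of $\cL$, and the entries \eqref{eq:Linv} of $\cL^{-1}$. For $\cK=\cK^\gamma$ we have $\cB=\Ui_\gamma$.
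\end{proposition}

\begin{proof}
Take $k_\mu=1$. The scalars $e_i$ and $f_i$ have nonzero degree, so they vanish. Then $c_i=1$, and no rescaling is needed in Proposition~\ref{prop:H}. Thus $\rho|_{\HH}=\varepsilon$.

If $c_{j,\tau j}=0$ and $\alpha_j\perp Q_\bullet$, then
\[
(q_j-q_j^{-1})[B_j,B_{\tau j}]=\gamma_jK_{\tau j}K_j^{-1}-\gamma_{\tau j}K_jK_{\tau j}^{-1}+(\gamma_{\tau j}-\gamma_j)K_j^{-1}K_{\tau j}^{-1}.
\]
If $\gamma_j\ne\gamma_{\tau j}$, then $K_j^{-1}K_{\tau j}^{-1}\in\Ui_\gamma$. Applying $\rho$ and using \eqref{eq:kill} gives $0=\gamma_j-\gamma_{\tau j}$, a contradiction. So $\gamma\in\Gamma$ without any rescaling. With $\sigma_j=b_j$ we have $\sigma\in\Sigma_\gamma$ and $\Ui_{\gamma,\sigma}\subset\cB$.

For the reverse inclusion, write $b\in\cB$ as $\sum_au_ap_a$. Here the $u_a$ run over a weight basis of $\U^-$, of weights $-\beta_a$, and $p_a\in\U^{\ge0}$. Let $\beta_a$ be maximal with $p_a\ne0$. Let $\phi$ be the functional that sends $\sum_{a'}u_{a'}p'_{a'}$ to $\varepsilon(p'_a)$. Then $(\id\otimes\phi)\Delta b=p_a$. So $p_a\in\cB$, and $p_a\in\HH$ by Lemma~\ref{lem:plus}.

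Write $u_a$ as a polynomial in the $F_l$, and replace $F_j$ by $B_j+\sigma_jK_j^{-1}$ for $j\in\Iw$. This gives an element of $\Ui_{\gamma,\sigma}$ of the form $u_a+\sum_{\beta<\beta_a}\U^-_{-\beta}\U^{\ge0}$. Subtract its product with $p_a$ from $b$. Induction on the weights shows that $b\in\Ui_{\gamma,\sigma}$.

By Lemma~\ref{lem:plus}, $\cB$ contains at most one element of $F_j+(\F+\F E_j^\sharp)K_j^{-1}$. This gives the uniqueness of $\gamma$ and $\sigma$. The statement on generators follows from the construction of $\widehat F_i$, $\widehat E_i$ and $\widehat B_j$. For $\cK^\gamma$, Theorem~\ref{thm:AV} shows that $w=\wb$ and $\Ui_\gamma\subset\cB$. So its parameters are $(\gamma,0)$.
\end{proof}

\section{The classification}\label{sec:class}

In this section we prove the main theorem, and then specialize it to scalar $K$-matrices and to finite type.

\subsection{Irreducible $K$-matrices}

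By Proposition~\ref{prop:scalar}, the entries of $(\cL^\gamma)^{\pm1}$ lie in $\Ui_\gamma$. So for any finite-dimensional representation $\rho\colon\Ui_\gamma\to\End(M)$ we can form
\[
\cK^{\gamma,\rho}=\rho(\cL^\gamma)=\rho(R\,\cK^\gamma S).
\]
By Lemma~\ref{lem:L}, this is a $K$-matrix with values in $M$.

\begin{theorem}\label{thm:main}
Let $\U$ be the quantum group of a symmetrizable Kac--Moody algebra, and let $\tau$ be a diagram involution.
\begin{enumerate}
\item The $K$-matrix $\cK^{\gamma,\rho}$ is irreducible if and only if $\rho$ is irreducible.
\item Every irreducible $K$-matrix is of the form $\cK=\zeta\,\cK^{\gamma,\rho}$. Here $(\Ib,\tau)$ is a generalized Satake diagram, $\gamma\in\Gamma$, $\rho$ is a finite-dimensional irreducible representation of $\Ui_\gamma$, and $\zeta\in Z$.
\item The diagram $(\Ib,\tau)$ is determined by $\cK$. The restriction of $\rho$ to $\U^0_\theta$ is determined up to a character of $P^\theta$. Together with $\cK$, this restriction determines $\gamma$ and $\rho$.
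\end{enumerate}
\end{theorem}

\begin{proof}
We first record two properties of $\cK'=\cK^{\gamma,\rho}$.

By \eqref{eq:coL}, the dressed matrix of $\cK'$ is $\hr(\cL^\gamma)$. Since the entries of $\cL^\gamma$ are homogeneous, $\hr(\U^0_\theta)\subset\cB(\cK')$. Lemma~\ref{lem:L} and Proposition~\ref{prop:scalar} therefore give
\begin{equation}\label{eq:K'1}
\hr(\Ui_\gamma)\subset\cB(\cK').
\end{equation}
By Theorem~\ref{thm:AV} and \eqref{eq:RS},
\begin{equation}\label{eq:K'2}
\cK'v_\lambda\in v_{\wb\lambda}\otimes\F^\times\rho(K_{\tau\lambda-\wb\lambda})+(\text{terms of weight}>\wb\lambda).
\end{equation}

(1) If $\cK'$ is irreducible, then clearly so is $\rho$. Conversely, let $\rho$ be irreducible, and let $M'\subset M$ be stable under the entries of $\cK'$. The algebra $\U^0_\theta$ acts semisimply on $M$, and its characters differ by factors $q^{(\,\cdot\,,\beta)}$ with $\beta\in Q$. These characters are separated by the entries $\rho(K_{\tau\lambda-\wb\lambda})$. So $M'$ is stable under $\U^0_\theta$.

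With $V^0$ and $V^1$ as in the proof of Proposition~\ref{prop:B}, $\cK'$ preserves the finite-dimensional space $(V^0\oplus V^1)\otimes M'$. Hence so does its inverse. Thus $M'$ is stable under all the generators of $\Ui_\gamma$ listed in Proposition~\ref{prop:scalar}, and $M'$ equals $0$ or $M$.

(2) Let $\Ib$, $\gamma$ and $\rho$ be given by Propositions~\ref{prop:Ib}, \ref{prop:rho} and \ref{prop:Satake}. Put $\cK'=\cK^{\gamma,\rho}$, and fix $\lambda\in P^+$. By \eqref{eq:K'2} there is $\zeta(\lambda)\in\F^\times$ such that, for $D=\cK-\zeta(\lambda)\cK'$, all weights of $Dv_\lambda$ are $>\wb\lambda$. By Proposition~\ref{prop:rho} and \eqref{eq:K'1},
\begin{equation}\label{eq:D}
\hr(u)\,D=D\,\psi\hr(u)\qquad(u\in\Ui_\gamma).
\end{equation}
In particular $Dv_\lambda\in V^0\otimes\A$ satisfies \eqref{eq:Fx} for all $i\in\Ib$. So a component of $Dv_\lambda$ of minimal weight is killed by all $F_i$ with $i\in\Ib$. In $V^0$ this happens only in weight $\wb\lambda$. Hence $Dv_\lambda=0$.

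Next we show that $v_\lambda\otimes M$ generates $V(\lambda)\otimes M$ under $\psi\hr(\Ui_\gamma)$. For $j\in\Iw$, put $\nu_j=\alpha_j-\pr\alpha_j$. Then $K_{\nu_j}$ commutes with $\U_\bullet$, and
\[
(F_jK_j+\gamma_jE_j^\sharp)K_{-\nu_j}\in\Ui_\gamma .
\]
Apply the adjoint action of an element of $\U_\bullet\cap\U^-$ that sends $E_j^\sharp$ to $E_{\tau j}$. This shows that $\Ui_\gamma$ meets $E_{\tau j}K_{-\nu_j}+\U^{\le0}$. It also contains $E_i$ for $i\in\Ib$. So for each $l\in\I$, the algebra $\psi\hr(\Ui_\gamma)$ contains an element of
\[
m\otimes F_lK_\mu+\A\otimes\U^{\ge0}
\]
for some $\mu$ and some invertible $m$. The generation statement follows by induction on the weight.

By \eqref{eq:D} we conclude that $\cK=\zeta(\lambda)\cK'$ on $V(\lambda)\otimes M$. Both families satisfy \eqref{eq:fusion}. So $\zeta(\nu)=\zeta(\lambda)\zeta(\lambda')$ whenever $V(\nu)$ is a summand of $V(\lambda)\otimes V(\lambda')$. Taking $\nu=\lambda+\lambda'$ shows that $\zeta$ extends to a character of $P$. Taking $\nu=\lambda+\lambda'-\alpha_j$ shows that it is trivial on $Q$. Finally, $\rho$ is irreducible by (1).

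(3) By \eqref{eq:K'2}, $\wb$ is the element $w$ of Proposition~\ref{prop:w}. So $\Ib$ is determined. By \eqref{eq:K'1} and Lemma~\ref{lem:grading}, $\rho(K_\mu)\in\F^\times k_\mu$ for $\mu\in P^\theta$.

Suppose that two pairs $(\gamma,\rho)$ and $(\gamma',\rho')$ give $\cK$ and agree on $\U^0_\theta$. For $u=E_i$ or $F_i$ with $i\in\Ib$, the difference $\hr(u)-\hr'(u)\in\cB$ has the form $m\otimes K_\mu$, with $m$ of nonzero degree. So it vanishes. The difference of the images of the $j$th generators, for $j\in\Iw$, lies in $\cB\cap(\A\otimes(\F\oplus N_j)K_j^{-1})$. This intersection is zero by Lemma~\ref{lem:plus}. Hence $\gamma=\gamma'$ and $\rho=\rho'$.
\end{proof}

\subsection{Quasitriangular coideal subalgebras}

\begin{corollary}\label{cor:scalar}
The map $(\Ib,\gamma,\sigma)\mapsto\cK^{\gamma,\rho_\sigma}$ is a bijection from the set of triples, where $(\Ib,\tau)$ is a generalized Satake diagram, $\gamma\in\Gamma$ and $\sigma\in\Sigma_\gamma$, onto the set of $Z$-orbits of scalar $K$-matrices.
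\end{corollary}

\begin{proof}
Use the pair $(\gamma,\rho_\sigma)$ of Proposition~\ref{prop:scalar} in the proof of Theorem~\ref{thm:main}(2). This gives surjectivity. Injectivity follows from Theorem~\ref{thm:main}(3).
\end{proof}

The set $\Sigma_\gamma$ can be larger than the parameter set of \cite{Ko14}. For example, it contains the special boundary parameters of affine Toda theory \cite{BB10}. In finite and affine type, the characters of $\Ui_\gamma$ are classified in \cite{Sch26}.

Following \cite{Ko20,AV25b}, we call a right coideal subalgebra $B\subset\U$ \emph{quasitriangular} if there is a scalar $K$-matrix $\cK$ with the following two properties: $b\,\cK=\cK\psi(b)$ for all $b\in B$, and the entries of $(R\cK S)^{\pm1}$ lie in $B$.

\begin{corollary}\label{cor:RV}
The algebras $\Ui_{\gamma,\sigma}$ are quasitriangular. Conversely, let $B$ be a quasitriangular right coideal subalgebra of $\U$. Then there are a generalized Satake diagram, $\gamma\in\Gamma$ and $\sigma\in\Sigma_\gamma$ such that $B$ and $\U^0_\theta$ together generate $\Ui_{\gamma,\sigma}$.
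\end{corollary}

\begin{proof}
By \eqref{eq:K'1} and Proposition~\ref{prop:scalar}, $\cB(\cK^{\gamma,\rho_\sigma})=\Ui_{\gamma,\sigma}$. This gives the first assertion. If $B$ is quasitriangular with $K$-matrix $\cK$, then $B\subset\cB(\cK)$, and $B$ contains the entries of $\cL^{\pm1}$. Now apply Proposition~\ref{prop:scalar}.
\end{proof}

The appearance of $\U^0_\theta$ reflects the freedom to choose the lattice of Cartan elements. In finite type, Corollary~\ref{cor:RV} is the conjecture of \cite{RV20}, with $\sigma$ allowed to range over $\Sigma_\gamma$.

\subsection{Finite type}

Assume now that $\U$ is of finite type. Let $\tau_0=-w_0$ be the opposition involution. For $\tau=\tau_0$, the subset $\Ib=\I$ gives a scalar $K$-matrix $T$ with $uT=T\psi(u)$ for all $u\in\U$. The substitution $\cK=\mathsf K\,T$ turns \eqref{eq:RE} into the familiar equation
\begin{equation}\label{eq:REstd}
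R\,\mathsf K_1R_{21}\mathsf K_2=\mathsf K_2R\,\mathsf K_1R_{21}.
\end{equation}
For general $\tau$, the same substitution gives its version twisted by $\tau_0\tau$.

Let $\mathcal A_\tau=\bigoplus_{\lambda\in P^+}V(\lambda)^*\otimes V(\lambda)$ be the twisted reflection equation algebra. Its product is defined by imposing \eqref{eq:fusion} on the universal matrix. For $\tau=\tau_0$ and $P$ the weight lattice, it is isomorphic to the locally finite part of the simply connected quantum group \cite{JL94,Ca93}. The entries of $\zeta\cL^\gamma$ define homomorphisms $\mathcal A_\tau\to\Ui_\gamma$.

\begin{corollary}\label{cor:REA}
The finite-dimensional simple $\mathcal A_\tau$-modules are exactly the pullbacks of finite-dimensional simple modules over $\imath$quantum groups along these homomorphisms. The characters of $\mathcal A_\tau$ are parametrized by Corollary~\ref{cor:scalar}.
\end{corollary}

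\begin{proof}
A module structure on $M$ is a natural family $\cK_V$ that satisfies \eqref{eq:fusion} and is the identity on the trivial module. Naturality for the evaluation map $V^*\otimes V\to\F$ gives $\mathrm{ev}\circ\cK_{V^*}S\,\cK_V=\mathrm{ev}$. So $\cK_V$ is injective, hence invertible, and Theorem~\ref{thm:main} applies.
\end{proof}

Finally, let $V$ be a simple module such that the $R$-matrices generate $\End_\U(V^{\otimes n})$ for all $n$. By \cite{LZ06}, this holds for the vector representations of types $A$, $B$ and $C$, and for the $7$-dimensional representation of $G_2$. Take for $P$ the lattice spanned by the weights of $V$, and assume that it is $\tau$-stable, as it is in these examples.

\begin{corollary}\label{cor:matrix}
Let $\mathsf L$ be an invertible operator on $V\otimes M$ that satisfies $R\,\mathsf L_1S\,\mathsf L_2=\mathsf L_2S\,\mathsf L_1R$, and whose entries act irreducibly on $M$. Then $\mathsf L$ is a scalar multiple of some $\cK_V^{\gamma,\rho}$.
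\end{corollary}

\begin{proof}
Define $\mathsf L^{(n)}$ on $V^{\otimes n}\otimes M$ by \eqref{eq:fusion}. It commutes with the braid group action, and so with $\End_\U(V^{\otimes n})$. It therefore induces an operator $\mathsf L_{\lambda,n}$ on $V(\lambda)\otimes M$ whenever $V(\lambda)$ occurs in $V^{\otimes n}$. Every $\lambda\in P^+$ occurs for some $n$.

If the trivial module occurs in degree $n$, then \eqref{eq:fusion} gives
\[
\mathsf L_{\lambda,m+n}=\mathsf L_{0,n}\mathsf L_{\lambda,m}=\mathsf L_{\lambda,m}\mathsf L_{0,n}.
\]
So the $\mathsf L_{0,n}$ are nonzero scalars, multiplicative in $n$. After multiplying $\mathsf L$ by a scalar, we may assume that they all equal $1$.

Suppose that $V(\lambda)$ occurs in degrees $m$ and $m'$, and that its dual occurs in degree $l$. Then the trivial module occurs in degrees $m+l$ and $m'+l$. Hence $\mathsf L_{\lambda,m}=\mathsf L_{\lambda,m+m'+l}=\mathsf L_{\lambda,m'}$. So $\mathsf L$ extends to an irreducible $K$-matrix, and Theorem~\ref{thm:main} applies.
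\end{proof}

\appendix

\section{Proof of the identity \eqref{eq:A2}}\label{app}

Write $E,F,K$ for $E_i,F_i,K_i$, and $e,f,k$ for $E_j,F_j,K_j$. Put $[x,y]_c=xy-cyx$. We have $B_j=f+\gamma_jG$ with $G=(Ee-p^{-1}eE)k^{-1}$. Set
\[
e'=eK^{-1}k^{-1},\qquad f'=[f,F]_{p^{-1}} .
\]
The commutation relations of $\U$ give
\begin{equation}\label{eq:G}
[G,F]_{p^{-1}}=-p^{-1}e',\qquad [G,f]_{p^2}=pE .
\end{equation}
Hence $[B_j,F]_{p^{-1}}=f'-\gamma_jp^{-1}e'$. The Serre relations give $[f,f']_p=0$ and $[G,e']_p=0$. So the left side of \eqref{eq:A2} equals
\[
\big[B_j,[B_j,F]_{p^{-1}}\big]_p=\gamma_j\big([G,f']_p-p^{-1}[f,e']_p\big).
\]
Using \eqref{eq:G} twice, we find
\[
[G,f']_p=pEF-p^{-1}FE-p\,fe'+p^{-2}e'f .
\]
Therefore the left side of \eqref{eq:A2} is
\[
\gamma_j\big(pEF-p^{-1}FE+[2]\,(p^{-1}e'f-fe')\big).
\]
Now
\[
p^{-1}e'f-fe'=[e,f]K^{-1}k^{-1}=\frac{(1-k^{-2})K^{-1}}{p-p^{-1}},
\]
and
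\[
pEF-p^{-1}FE+\frac{[2]K^{-1}}{p-p^{-1}}=(p-p^{-1})\Omega .
\]
This proves \eqref{eq:A2}.

\end{document}
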